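\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{Eigenvector Multifractality and Freezing\\
in the Anderson Model on a Cayley Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Anderson Hamiltonian on a finite rooted $K$-ary tree with
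$N$ vertices, for every $K\ge2$, every disorder strength, and a class of
potentials that includes the uniform, Gaussian and Cauchy laws. A Kac--Rice
formula for one eigenpair represents an eigenvector at a fixed energy $E$ as
a branching Markov chain. We prove that the real self-consistency equation
driving this chain has a unique solution, which attracts every boundary
condition exponentially fast. It follows that the eigenvectors carrying the
spectral measure of the root have squared amplitude $N^{-D(E)+o(1)}$ there,
with an explicit exponent $D(E)$. This exponent is always smaller than one,
and it is positive exactly in the delocalized phase of the infinite tree. We
compute the multifractal exponents of the amplitude moments and show that
they depend linearly on the distance from the root. We also find the
inverse participation sums and amplitude counts of a single eigenvector,
which exhibit freezing. These results establish the non-ergodic phase
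predicted for Cayley trees in the physics literature.
\end{abstract}

\noindent\textbf{Keywords.} Anderson model; Cayley tree; multifractality;
non-ergodic delocalization; Kac--Rice formula; branching random walk.

\medskip
\noindent\textbf{Mathematics Subject Classification (2020).}
82B44, 47B80, 60J80.

\tableofcontents

\section{Introduction}

The spectral weight of a site in a disordered system of size $N$ can be
shared among eigenvectors in different ways. In an ergodic phase, of order
$N$ eigenvectors contribute $1/N$ each. In a localized phase, a bounded
number of them carry almost everything. A non-ergodic delocalized phase lies
in between: the relevant eigenvectors have weight $N^{-D}$, with $0<D<1$. For
the Anderson model on $\mathbb Z^d$, $d\ge3$, such behaviour is expected only
at a mobility edge. On a finite Cayley tree it has been predicted to occupy
a whole phase.

Our model is
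\[
 H=V-A\qquad\text{on }\ell^2(T_n),
\]
where $T_n$ is the rooted $K$-ary tree of depth $n$, $A$ is its adjacency
matrix, and the potential $V$ is i.i.d. Let $(E_i,u_i)$ be the normalized
eigenpairs. The statistics of the amplitudes at a vertex $x$ are described by
\[
 P_q(x,E)=\E\sum_i|u_i(x)|^{2q}\,\delta(E-E_i)=N^{-\tau_q+o(1)},
 \qquad N=|T_n|.
\]
Ergodicity corresponds to $\tau_q=q-1$, and multifractality to a nonlinear
$\tau_q$. In this paper we determine $D$ and $\tau_q$, together with the
spatial distribution of the mass of the eigenvectors concerned.

\subsection{Background and motivation}

Abou-Chacra, Anderson and Thouless \cite{AAT} reduced localization on the
infinite tree to a distributional fixed-point equation and an associated
linear integral operator. Localization at strong disorder was proved in
\cite{AM}, and absolutely continuous spectrum at weak disorder in
\cite{Klein,ASW}. Aizenman and Warzel \cite{AW} characterized the
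delocalized phase through fractional moments of the Green function. The
fixed-point equation at real energy has been analysed near the Cauchy law,
at strong disorder, and for large $K$ \cite{AK,Bapst,AL}. For large $K$,
Aggarwal and Lopatto \cite{AL} established the mobility edge.

Whether the delocalized states are ergodic has been the subject of a long
debate \cite{MG,DAKS,KAI}. Tikhonov and Mirlin \cite{TM} argued that a
finite tree differs from a random regular graph in this respect. They used
a travelling-wave analysis of a supersymmetric $\sigma$-model to predict
fractal amplitudes at the root. Sonner, Tikhonov and Mirlin \cite{STM}
predicted that $\tau_q$ is linear in the depth of the observation point, and
tested this numerically for the Anderson model. Kravtsov, Altshuler and
Ioffe \cite{KAI} obtained a fractal dimension by replica symmetry breaking.
The mechanism behind these predictions is the freezing of directed polymers
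on trees \cite{DS}.

The form of our exponents is therefore not new. What we add is a proof for
the Anderson model itself, and we know of no earlier one. The closest
rigorous results are the following. Aizenman and Warzel \cite{canopy} proved
Poisson eigenvalue statistics on finite trees. That result concerns the
majority of eigenvectors and does not determine the amplitudes in the
interior. Poudevigne and Wildemann \cite{PW} proved an intermediate phase on
finite trees for the $\mathbb H^{2|2}$ model, whose field has independent
increments. Non-ergodic delocalization is also known for the mean-field
Rosenzweig--Porter ensemble \cite{vSW}. For that ensemble Fyodorov,
Shcherbina and Shcherbina \cite{FSS} found piecewise linear spectra and no
freezing.

\subsection{Main results and method}

We take from \cite{FSS}, which builds on \cite{Fyo}, the idea of
conditioning on one eigenpair by the Kac--Rice formula and reading all
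amplitude statistics from an exact projective density. Here the randomness
is diagonal, so the change of variables is of the type used by Kunz and
Souillard \cite{KS}. On a tree the tangent determinant is a single product,
and the ratios of neighbouring amplitudes form a branching Markov chain.

The transitions of this chain depend on the distance to the leaves, through
the iterates of a nonlinear map on probability laws. Their convergence is
the main difficulty. The energy is real, and in the delocalized phase the
individual Green functions do not forget the boundary. We observe that the
map is \emph{holomorphic} for a natural complex structure on probability
laws, and that one of its iterates maps all laws strictly inside this set.
The argument of the Earle--Hamilton theorem \cite{EH} then gives exponential
convergence without any small parameter.

We obtain the following.
\begin{enumerate}
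\item The squared amplitude at the root is $N^{-D+o(1)}$, where $D$ is the
rescaled velocity of a branching random walk. We have $D<1$ at every
disorder strength, and $D>0$ precisely in the delocalized phase.
\item In that phase $\tau_q$ has a strictly concave branch and a linear
branch. It is an affine function of the relative depth of the observation
point.
\item An eigenvector seen from the root has a nonlinear amplitude-counting
spectrum. Its participation sums freeze at some $q<1$, and its mass sits on
$N^{o(1)}$ vertices close to the leaves.
\end{enumerate}

The model and the theorems are stated in Section~\ref{s:model}.
Section~\ref{s:KR} gives the Kac--Rice density and its branching form. In
Section~\ref{s:proofs} we study the transfer operator and prove the theorems.
The self-consistency equation is solved in the Appendix.

\section{Model}\label{s:model}

Fix $K\ge2$. The tree $T_n$ has root $o$, every vertex of depth less than
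$n$ has $K$ children, and $N=|T_n|\asymp K^n$. The \emph{height} of a vertex
is $n$ minus its depth. Put
\[
 \jb t=\sqrt{1+t^2},\qquad \varpi(t)=\pi^{-1}\jb t^{-2}.
\]
The variables $V_y$ are independent with density $\rho$. We assume that, for
some $C,\beta>0$,
\begin{equation}\label{rho}
 \rho\le C\varpi,\qquad
 \int|\rho(t+\delta)-\rho(t)|\,dt\le C|\delta|^\beta\quad(\delta\in\R).
\end{equation}
We call $E$ \emph{admissible} if it lies at distance less than $2\sqrt K$
from an open interval on which $\rho$ is bounded below by a positive
constant. For Gaussian or Cauchy disorder every energy is admissible. For
uniform disorder the admissible energies form the interior of the spectrum of
the infinite tree. We fix an admissible $E$. Constants $c,C>0$ may depend on
$K,\rho,E$.

For a probability law $\mu$ on $\R$, let $R\mu$ be the law of
\begin{equation}\label{R}
 \frac1{V-E-\Gamma_1-\dots-\Gamma_K},
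\end{equation}
where $V\sim\rho$ and $\Gamma_i\sim\mu$ are independent.
Proposition~\ref{p:fixed} shows that $R$ has exactly one fixed point, with a
density $p$. Let $k$ be the density of $V-E-\Gamma_1-\dots-\Gamma_{K-1}$ when
$\Gamma_i\sim p$. On bounded functions define
\begin{equation}\label{Ls}
 (\cL_sf)(t)=\jb t^{2-s}\int k(t+g)\,\jb g^{s-2}f(1/g)\,dg .
\end{equation}
This is a conjugate of the operator of \cite{AAT}. Let $\lambda(s)$ be its
spectral radius, and put
\[
 \Lambda(s)=\log\bigl(K\lambda(s)\bigr),\qquad
 S(s)=\Lambda(s)-s\Lambda'(s),\qquad
 L=-\int p(g)\log|g|\,dg .
\]
Lemmas~\ref{l:PF} and~\ref{l:Lyap} show that $\Lambda$ is analytic and
strictly convex on $[0,2]$, and that
\begin{equation}\label{Lam}
 \Lambda(s)=\Lambda(2-s),\qquad \Lambda(0)=\log K,\qquad
 \Lambda'(2)=L>\tfrac12\log K .
\end{equation}
Thus $S$ decreases strictly from $\log K$ to $\log K-2L<0$. It has a unique
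zero $s_*\in(0,2)$. Set
\begin{equation}\label{D}
 a_*=\Lambda'(s_*)=\min_{0<s\le2}\frac{\Lambda(s)}s,\qquad
 D=D(E)=\frac{2\max(a_*,0)}{\log K}.
\end{equation}
Since $a_*<\Lambda(2)/2$ and $S(1)=\Lambda(1)$, we have
\begin{equation}\label{phase}
 D<1,\qquad\text{and}\qquad
 D>0\iff s_*>1\iff\Lambda(1)>0 .
\end{equation}

\subsection{Main results}

For $x\in T_n$ define the mean local density of states $\nu_x$ and the
Kac--Rice law $\bP_{x,E}$ by
\begin{equation}\label{Palm}
 \E\sum_iu_i(x)^2F(E_i,[u_i])=\int\nu_x(E)\,\bE_{x,E}F(E,[u])\,dE .
\end{equation}
Here $[u]$ is the line through the real unit vector $u$. Thus $\bP_{x,E}$
describes an eigenvector drawn from the spectral measure of $\delta_x$,
conditioned on having energy $E$. Section~\ref{s:KR} provides an explicit
version for every admissible $E$ and large $n$. We use that version, and we
set
\[
 P_q(x,E)=\nu_x(E)\,\bE_{x,E}|u_x|^{2q-2}.
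\]
In the first two theorems $x=x(n)$ has depth $\sigma n+o(n)$, where
$0\le\sigma<1$.

\begin{theorem}[Fractal dimension]\label{t:D}
Under $\bP_{x,E}$,
\[
 -\frac{\log u_x^2}{\log N}\longrightarrow(1-\sigma)D(E)
 \qquad\text{in probability}.
\]
If $\Lambda(1)\le0$, which includes the critical case, then
$\bP_{o,E}(|u_o|<\delta)\le C\delta$ for all $\delta>0$ and all large $n$.
\end{theorem}

For $0<\theta\le2$ put
\begin{equation}\label{kappa}
 \kappa(\theta)=\theta\Bigl(\min_{\theta\le s\le2}\frac{\Lambda(s)}s\Bigr)_+,
 \qquad\text{and let }\kappa(0)=0 .
\end{equation}

\begin{theorem}[Multifractal exponents]\label{t:tau}
For $0\le q\le1$ the limit $\tau_q=-\lim\log P_q(x,E)/\log N$ exists. With
$\theta=2-2q$,
\begin{equation}\label{tau}
 \tau_q=-\frac{(1-\sigma)\,\kappa(\theta)
 +\sigma\bigl(\kappa(\theta)+\log\lambda(\theta)\bigr)_+}{\log K}.
\end{equation}
If $\rho$ has finite moments of all orders, the limit also exists for $q>1$
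and equals $(1-\sigma)D\,(q-1)$.
\end{theorem}

At the root, and in the phase $\Lambda(1)>0$, this becomes
\begin{equation}\label{tauroot}
 \tau_q=\begin{cases}
 -\Lambda(2q)/\log K,&0\le q\le q_*,\\
 D\,(q-1),&q\ge q_*,
 \end{cases}
 \qquad q_*=1-\frac{s_*}2\in\Bigl(0,\frac12\Bigr),
\end{equation}
with the same moment condition for $q>1$.

\paragraph{Physical origin of the two branches.}
The amplitude at the root is small because the eigenvector grows towards the
leaves. About $e^{nS(s)}$ vertices have an amplitude $e^{n\Lambda'(s)}$ times
that of the root. A typical sample contains only those values with
$S(s)\ge0$, so the largest growth rate is $a_*$. This gives the linear
branch. For small $q$ the moment is dominated by eigenvectors that are rare
under $\bP_{o,E}$ and contain one path growing faster than $a_*$. These give
the curved branch.

\begin{theorem}[Participation sums and amplitude counts]\label{t:IPR}
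Let $\Lambda(1)>0$. The following hold in probability under $\bP_{o,E}$. For
$q>0$, the sum $I_q=\sum_y|u_y|^{2q}$ satisfies
\[
 \frac{\log I_q}{\log N}\longrightarrow
 \begin{cases}
 \Lambda(2q)/\log K-qD,&q\le s_*/2,\\
 0,&q\ge s_*/2 .
 \end{cases}
\]
For $\alpha>0$,
\[
 \frac{\log\#\{y:u_y^2\ge N^{-\alpha}\}}{\log N}\longrightarrow
 f(\alpha)=\min_{0\le s\le2}
 \Bigl\{\frac{\Lambda(s)}{\log K}+\frac s2(\alpha-D)\Bigr\}.
\]
For $\eps>0$, the mass of $u$ on the vertices of height at least $\eps n$
tends to zero.
\end{theorem}

\begin{corollary}[Freezing]
Let $\Lambda(1)>0$ and $\eps>0$. With $\bP_{o,E}$-probability tending to
one, $\max_yu_y^2\ge N^{-\eps}$, and at most $N^\eps$ vertices of height less
than $\eps n$ carry all but $\eps$ of the mass of $u$.
\end{corollary}

\begin{proof}
We have $\max u_y^2\ge I_2=N^{o(1)}$. Choose $q\in(s_*/2,1)$. The entries
with $u_y^2<N^{-\eps}$ have total mass at most $N^{-\eps(1-q)}I_q\to0$, and
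there are at most $N^\eps$ other entries. Now apply the last assertion of
Theorem~\ref{t:IPR}.
\end{proof}

The next theorem identifies $\{D>0\}$ with the delocalized phase. Let
$H_\infty$ be the operator on the infinite rooted tree, and put
\[
 B(E)=\lim_{\eta\downarrow0}\|(H_\infty-E-i\eta)^{-1}\delta_o\|^2\in(0,\infty].
\]

\begin{theorem}[Relation to the infinite tree]\label{t:inf}
If $D(E)=0$, then $B(E)<\infty$ almost surely. If $D(E)>0$, then
$B(E)=\infty$ almost surely. Consequently, within the admissible energies,
the spectral measure of $\delta_o$ for $H_\infty$ is almost surely pure point
on $\{D=0\}$ and has no atoms in $\{D>0\}$.
\end{theorem}

Both phases therefore occur, by \cite{AM,Klein,ASW}. Convexity also gives
the sufficient condition $\Lambda(1)\ge\log K-L>0$, which is the Lyapunov
criterion of \cite{AW}. For example, take centred Cauchy disorder of width
$\gamma$. Then $p$ is the Cauchy law with parameter $g\in\mathbb C_+$, where
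$Kg^2+(E+i\gamma)g+1=0$, and $L=-\log|g|$. Hence $0<D<1$ whenever
\[
 \frac{E^2}{(K+1)^2}+\frac{\gamma^2}{(K-1)^2}<1 .
\]

\section{Exact Kac--Rice density}\label{s:KR}

\subsection{Kac--Rice formula}

Fix $x\in T_n$ and orient all edges away from $x$. Write $y^-$ for the
predecessor of $y$, and $y\to z$ if $z^-=y$. For a vector $u$ without zero
entries put
\[
 \varphi=u/u_x,\qquad
 \Gamma_y=\varphi_y/\varphi_{y^-},\quad X_y=1/\Gamma_y\quad(y\ne x),
 \qquad X_x=0 .
\]
The variables $(X_y)_{y\ne x}$ are coordinates on projective space. We call
$X_y$ the \emph{type} of $y$.

\begin{proposition}\label{p:KR}
For every measurable $F\ge0$,
\[
 \E\sum_iF(E_i,[u_i])=\int F(E,[\varphi])\,\|\varphi\|^2
 \prod_y\rho\Bigl(E+X_y+\sum_{y\to z}\Gamma_z\Bigr)\,dE\prod_{y\ne x}dX_y .
\]
\end{proposition}

\begin{proof}
Almost surely no eigenvector has a zero entry. Otherwise there is a vertex
$y$ with $u_y=0$ and a nonzero neighbour. The eigenvalue equation at $y$
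forces a second nonzero neighbour. Then two components of $T_n\setminus\{y\}$
share an eigenvalue, which has probability zero by independence. In
particular the spectrum is simple.

A pair $(E,[\varphi])$ is an eigenpair for exactly one potential, namely
\begin{equation}\label{Vphi}
 V_y=E+\sum_{z\sim y}\frac{\varphi_z}{\varphi_y}
 =E+X_y+\sum_{y\to z}\Gamma_z .
\end{equation}
By the area formula it suffices to find the Jacobian of this map. Use the
coordinates $E$ and $\log|\varphi_y|$, $y\neq x$, and multiply row $y$ by
$\varphi_y^2$. The first column becomes $(\varphi_y^2)_y$. Up to sign, the
others are the columns of the Laplacian with conductances
$\varphi_y\varphi_z$. The sum of all rows is $(\|\varphi\|^2,0,\dots,0)$. By
Kirchhoff's theorem the remaining minor is, up to sign, the product of the
conductances. The modulus of the Jacobian is thus
\[
 \|\varphi\|^2\prod_{y\ne x}\frac{|\varphi_y\varphi_{y^-}|}{\varphi_y^2}
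 =\|\varphi\|^2\prod_{y\ne x}|X_y| .
\]
Finally, $\prod d\log|\varphi_y|=\prod dX_y/|X_y|$.
\end{proof}

\subsection{Branching representation}

The weight $u_x^2=\|\varphi\|^{-2}$ in \eqref{Palm} cancels the only nonlocal
factor in Proposition~\ref{p:KR}. To interpret what remains, take i.i.d.\
potentials under $\PP$ and define, starting from the far ends of the tree,
\begin{equation}\label{rec}
 X_y=V_y-E-\sum_{y\to z}\Gamma_z,\qquad \Gamma_y=1/X_y .
\end{equation}
This change of variables is triangular with unit Jacobian. Let $r_y$ be the
density of the right side of the first equation, also for $y=x$. Let
$p_y(g)=g^{-2}r_y(1/g)$. We obtain
\begin{equation}\label{tilt}
 \nu_x(E)=r_x(0),\qquad
 \frac{d\bP_{x,E}}{d\PP}=\frac1{r_x(0)}\,
 \rho\Bigl(E+\sum_{x\to z}\Gamma_z\Bigr)
 \quad\text{as laws of }(V_y)_{y\ne x},
\end{equation}
and
\begin{equation}\label{Pq}
 P_q(x,E)=r_x(0)\,\bE_{x,E}\|\varphi\|^{2-2q}.
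\end{equation}

The product form of the density gives a branching Markov property. Given
$X_y$, the types beyond $y$ are independent of all other types. Their
conditional law is the same under $\PP$ and $\bP_{x,E}$. If $y\to z$, then
given $X_y=t$ the ratio $\Gamma_z$ has density
\begin{equation}\label{trans}
 \frac{k_{yz}(t+g)\,p_z(g)}{r_y(t)},
\end{equation}
where $k_{yz}$ is the $\PP$-density of
$V_y-E-\sum_{y\to z',\,z'\neq z}\Gamma_{z'}$.

\subsection{Final representation}

A single amplitude can be accidentally small, so we work with
\[
 w_y=(\varphi_y^2+\varphi_{y^-}^2)^{1/2}=|\varphi_y|\jb{X_y},\qquad w_x=1 .
\]
If $y\to z$, then $w_z/w_y=\jb{\Gamma_z}/\jb{X_y}$. Put
$m_y(t)=\jb t^2r_y(t)$, and let $\cL_s[k']$ denote \eqref{Ls} with $k'$ in
place of $k$. From \eqref{trans},
\begin{equation}\label{one}
 \E\bigl[(w_z/w_y)^sF(X_z)\,\big|\,X_y=t\bigr]
 =\frac{\cL_s[k_{yz}](m_zF)(t)}{m_y(t)} .
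\end{equation}
Along a path $y=z_0\to\dots\to z_j$ this iterates to
\begin{equation}\label{path}
 \E\bigl[(w_{z_j}/w_y)^s\,\big|\,X_y=t\bigr]
 =\frac{\bigl(\cL_s[k_{z_0z_1}]\cdots\cL_s[k_{z_{j-1}z_j}]\,m_{z_j}\bigr)(t)}
 {m_y(t)} .
\end{equation}

Call $y$ \emph{ordinary} if the branch beyond $y$ is its usual subtree $T_y$.
This holds unless $y$ lies on the path from $x$ to $o$, and it holds for
$y=o$ when $x=o$. For an ordinary vertex of height $h$ we write $r_h$ and
$p_h$ for its densities, so that $p_h=R^{h+1}\delta_0$. The kernel on the
edge from an ordinary vertex to a child of height $h$ is denoted by $k_h$.
By Lemma~\ref{l:dens} and Proposition~\ref{p:fixed}, there is $h_0$ such that
\begin{equation}\label{bounds}
\begin{gathered}
 p_h,r_h,k_h\le C\varpi,\qquad |k_h/k-1|\le Ce^{-ch}\qquad(h\ge0),\\
 p_h,r_h,k_h\ge c\varpi\quad(h\ge h_0),\qquad k\asymp\varpi .
\end{gathered}
\end{equation}
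We shall once use the \emph{stationary} tree, where each leaf receives $K$
independent self-energies of law $p$. There $p_h=p$ and $k_h=k$, and
\eqref{trans}--\eqref{bounds} remain valid.

\section{Transfer operator analysis}\label{s:proofs}

\subsection{The leading eigenvalue and the growth of amplitudes}

\begin{lemma}\label{l:PF}
For $s\in[0,2]$ there is $f_s$ with $c\le f_s\le C$ and
$\cL_sf_s=\lambda(s)f_s$. The function $\Lambda$ is analytic and strictly
convex on $[0,2]$, and it satisfies \eqref{Lam}.
\end{lemma}

\begin{proof}
The kernel of $\cL_s$ is comparable to
$\jb t^{2-s}\jb{t+g}^{-2}\jb g^{s-2}$, and the new type is $1/g$. We use
\begin{equation}\label{conv}
 \int\jb{t+g}^{-2}\jb g^{b}\,dg\asymp\jb t^{b},\qquad -2\le b<1 .
\end{equation}
Thus $\cL_s1\asymp1$ for $0\le s<3$, and $s\mapsto\cL_s$ is analytic in
operator norm for $0<\operatorname{Re}s<3$.

Let $s\in[0,2]$. We claim that the kernel of $\cL_s^3$ is comparable to
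$\varpi$, uniformly in the initial type. After one step the type has mass at
most $C$ on $[-1,1]$, and density at most $C\varpi$ outside. From a type in
$[-1,1]$, the density of $g$ is at most $C\jb g^{s-4}\le C\varpi(g)$. From a
type distributed as $\varpi$, it is
\[
 \asymp\jb g^{s-2}\int\jb t^{-s}\jb{t+g}^{-2}dt\asymp\varpi(g).
\]
As inversion preserves $\varpi$, the upper bound follows. For the lower
bound, the first step puts mass at least $c$ on types in $[-1,1]$: take
$|t+g|\le3$ and $|g|\ge1$. The second step gives density at least $c$ on
$|g|\le1$, that is, at least $c\varpi$ on types outside $[-1,1]$. The last
display is unchanged when restricted to $|t|\ge1$, so the third step proves
the claim.

By Birkhoff's theorem \cite{Birk}, a positive operator whose kernel lies
between two positive multiples of a fixed probability density has a simple,
isolated, dominant eigenvalue with a positive eigenfunction. Applied to
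$\cL_s^3$, and hence to $\cL_s$, this gives $f_s$. Analytic perturbation
theory shows that $\lambda$ is analytic near each point of $(0,2]$.

The symmetric form $Q(f,\tilde f)=\int f(1/t)\tilde f(t)\jb t^{-2}dt$
satisfies $Q(f,\cL_s\tilde f)=Q(\cL_{2-s}f,\tilde f)$. Taking $f=f_{2-s}$
and $\tilde f=f_s$ gives $\lambda(s)=\lambda(2-s)$. Let $r$ be the density of
$1/\Gamma$ for $\Gamma\sim p$. Then $f_2=1$ and $f_0=\jb t^2r$, both with
eigenvalue one. Since $f_0(1/t)\jb t^{-2}=p(t)$, first-order perturbation
theory gives
\[
 \lambda'(2)=\iint p(t)k(t+g)\log\frac{\jb g}{\jb t}\,dg\,dt
 =\E\log\frac{\jb{1/\Gamma}}{\jb\Gamma}=L .
\]
Lemma~\ref{l:Lyap} gives $2L>\log K$. Finally,
$\log\lambda(s)=\lim j^{-1}\log\cL_s^j1(0)$ is convex by H\"older's
inequality. It is analytic and has different slopes at $0$ and $2$, so it is
strictly convex.
\end{proof}

In the next three lemmas $y$ is an ordinary vertex of height $h\ge h_0$. We
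condition on $X_y=t$, and all estimates are uniform in $t\in\R$. Let $T_y^j$
be the set of descendants $j$ generations below $y$, and put
$Z_y=\sum_{z\in T_y}w_z^2$.

\begin{lemma}\label{l:first}
For $s\in[0,2]$ and $j\le h$,
\[
 \E\Bigl[\sum_{z\in T_y^j}(w_z/w_y)^s\Bigm|X_y=t\Bigr]\le Ce^{j\Lambda(s)} .
\]
If $j\le h-h_0$, the left side is also at least $ce^{j\Lambda(s)}$.
\end{lemma}

\begin{proof}
Apply \eqref{path} to each of the $K^j$ paths. By \eqref{bounds}, replacing
every kernel by $k$ and $m_{z_j}$ by $f_s$ costs a bounded factor, because
the errors $e^{-ch}$ are summable. Also $m_y\asymp1$.
\end{proof}

The lower bounds use an embedded branching process, as in \cite{Big}.

\begin{lemma}\label{l:growth}
Fix $s\in(0,2)$ and $\eps>0$, and let $h$ be large. Consider the event that
at least $\max(1,e^{h(S(s)-\eps)})$ vertices $z\in T_y$ satisfy
$w_z\ge w_ye^{h(\Lambda'(s)-\eps)}$. Its conditional probability is at least
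$c(s,\eps)>0$ if $S(s)>0$, and at least $e^{h(S(s)-\eps)}$ if $S(s)\le0$.
\end{lemma}

\begin{proof}
Put $a=\Lambda'(s)$ and fix a small $\delta>0$. For $z$ of height at least
$\ell+h_0$, call $z'\in T_z^\ell$ \emph{good} if
$|\log(w_{z'}/w_z)-a\ell|\le\delta\ell$. Apply Lemma~\ref{l:first} at
exponents slightly above and below $s$. It shows that the other vertices
contribute at most $Ce^{\ell(\Lambda(s)-c')}$ to the mean of
$\sum(w_{z'}/w_z)^s$, where $c'=c'(s,\delta)>0$. For a large fixed $\ell$
the good vertices therefore contribute at least $ce^{\ell\Lambda(s)}/2$.
Their mean number is then at least
\[
 b=e^{\ell(S(s)-3\delta)},
\]
whatever the type and height of $z$. We choose $\delta$ so that $b>1$ when
$S(s)>0$. Otherwise $b<1$.

Delete good vertices independently, with a probability depending on the type
and height of $z$, so that the mean becomes exactly $b$. Start from $y$ and
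iterate. Let $Y_i$ be the population after $i$ blocks. The families are
conditionally independent and have at most $K^\ell$ members. Hence
\[
 \E Y_i=b^i,\qquad
 \operatorname{Var}Y_i\le K^\ell\sum_{j=1}^ib^{2i-j}\le C(b^i+b^{2i}),
\]
with $C$ depending on $\ell$ and $b$. The Paley--Zygmund inequality gives
$\PP(Y_i\ge b^i/2)\ge c\min(1,b^i)$. Take $i=\lfloor(h-h_0)/\ell\rfloor$ and
$\delta<\eps/4$.
\end{proof}

\begin{lemma}\label{l:mom}
For $\theta\in[0,2]$, as $h\to\infty$,
\[
 \E\bigl[(Z_y/w_y^2)^{\theta/2}\bigm|X_y=t\bigr]=e^{h\kappa(\theta)+o(h)} .
\]
\end{lemma}

\begin{proof}
Let $0<\theta\le s\le2$. Then
$Z_y^{\theta/2}\le(\sum_{z\in T_y}w_z^s)^{\theta/s}$. Jensen's inequality and
Lemma~\ref{l:first} give the upper bound.

If $\kappa(\theta)=0$, the lower bound follows from $Z_y\ge w_y^2$.
Otherwise the minimum in \eqref{kappa} is attained at $s=\max(\theta,s_*)$,
where $S(s)\le0$. Keeping one vertex from Lemma~\ref{l:growth} gives the
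exponent $\theta\Lambda'(s)+S(s)$. This equals $\Lambda(\theta)$ if
$s=\theta$, and $\theta a_*$ if $s=s_*$. In both cases it is
$\kappa(\theta)$. For $\theta=2$, let $s\uparrow2$.
\end{proof}

From now on $x$ has height $h=(1-\sigma)n+o(n)$. By Lemma~\ref{l:dens}(a),
$r_x\asymp\varpi$. In particular $\nu_x(E)\asymp1$, and the density in
\eqref{tilt} is bounded.

\begin{lemma}\label{l:tail}
Fix $s\in(0,s_*)$, $\eps>0$ and $M>0$ with $\E|V|^M<\infty$. The value
$M=1/2$ is always allowed. Except with $\bP_{x,E}$-probability
$e^{-M\eps n+o(n)}$, at least $\max(1,e^{hS(s)-2\eps n})$ vertices $z$ below
$x$ satisfy $w_z\ge e^{h\Lambda'(s)-3\eps n}$.
\end{lemma}

\begin{proof}
We first produce many starting points. Put $\omega_z=1+|V_z-E|$, and let $z$
be a strict descendant of $x$ of height at least two. The equation
\[
 \varphi_{z^-}=(V_z-E)\varphi_z-\sum_{z\to z'}\varphi_{z'}
\]
shows that some child $z'$ has $w_{z'}\ge w_z/(C\omega_z)$. One of
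$|\varphi_{z'}|$ and $|\varphi_z|$ is at least $w_{z'}/2$. In the first case
all $K$ children of $z'$ have $w\ge w_{z'}/2$. In the second case all $K$
children of $z$ have $w\ge w_{z'}/2$, and we apply the first observation to
each of them. In either case $z$ has $K$ grandchildren $z''$ with
\[
 w_{z''}\ge\frac{w_z}{C\,\omega_z\,\omega_{(z'')^-}} .
\]

Start at a child $y$ of $x$, for which $w_y\ge1$, and put
$j=2\lceil\sqrt n\rceil$. We obtain $K^{j/2}$ vertices of $T_y^j$ with
$w\ge C^{-j}\prod\omega_z^{-1}$, where the product runs along the path from
$y$. By \eqref{tilt} and Markov's inequality, the probability that any path
of length $j$ from $y$ has $\prod\omega_z>e^{\eps n}$ is at most
\[
 CK^j(\E\omega^M)^je^{-M\eps n}=e^{-M\eps n+o(n)} .
\]
Now condition on the types down to the generation $T_y^j$. By \eqref{Vphi},
they determine the potentials just used. The subtrees of the selected
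vertices are conditionally independent, and each succeeds in
Lemma~\ref{l:growth} with probability at least $c$. All of them fail with
probability at most $\exp(-cK^{\sqrt n})$. One success is enough.
\end{proof}

\subsection{Proofs of Theorems \ref{t:D}--\ref{t:inf}}

\begin{proof}[Proof of Theorem \ref{t:tau} for $q\le1$]
Let $x=x_0,x_1,\dots,x_{n-h}=o$ be the path to the root. A \emph{side
vertex} is a child of some $x_j$ that does not lie on this path. Side
vertices are ordinary, and there are at most $K(n+1)$ of them. Every $x_j$
has one, because $K\ge2$. Hence
\[
 \frac1{K+1}\max_{y\text{ side}}Z_y\le\|\varphi\|^2\le\sum_{y\text{ side}}Z_y .
\]
Let $y$ be a side vertex at $x_j$. It has height $h+j-1$. Apply \eqref{path}
to $x_0\to\dots\to x_j\to y$. The kernels at $x_1,\dots,x_{j-1}$ are
$k_h,\dots,k_{h+j-2}$. By Lemma~\ref{l:dens}(a), the kernels at $x_0$ and
$x_j$ are at most $C\varpi$. They are at least $c\varpi$ if $j=0$ or
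$x_j\ne o$. Indeed, in these cases each of them includes a summand $\Gamma$
with density at least $c\varpi$; at $x_j\neq o$ we can take
$\Gamma_{x_{j+1}}$. Therefore
\[
 \bE_{x,E}\,w_y^\theta\le C\lambda(\theta)^j ,
\]
with a matching lower bound when $j=0$ or $j<n-h$. The Markov property and
Lemma~\ref{l:mom} now give
\begin{equation}\label{norm}
 \log\bE_{x,E}\|\varphi\|^\theta
 =\max_{0\le j\le n-h}\bigl\{j\log\lambda(\theta)+(h+j)\kappa(\theta)\bigr\}+o(n).
\end{equation}
The maximum is attained at an endpoint. Together with \eqref{Pq} this proves
\eqref{tau}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:D}, and of Theorem \ref{t:tau} for $q>1$]
Put $a=\max(a_*,0)$, so that $a<L$. For small $\theta>0$ we have
$\kappa(\theta)=\theta a$ and $\log\lambda(\theta)=-L\theta+O(\theta^2)$.
The maximum in \eqref{norm} is then at $j=0$. Markov's inequality gives
$\log\|\varphi\|\le ah+\eps n$ with probability tending to one. The reverse
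bound follows from $\|\varphi\|\ge1$ if $a=0$, and from Lemma~\ref{l:tail}
with $s\uparrow s_*$ if $a>0$. Since $u_x^2=\|\varphi\|^{-2}$, the first
assertion of Theorem~\ref{t:D} follows.

If all moments of $\rho$ are finite, the event
$\log\|\varphi\|<ah-\eps n$ has probability smaller than any exponential in
$n$. As $\|\varphi\|\ge1$, we get
$\bE_{x,E}\|\varphi\|^{-\theta}=e^{-\theta ah+o(n)}$ for every $\theta>0$.
This completes Theorem~\ref{t:tau}.

Now let $\Lambda(1)\le0$. We prove that, for ordinary $y$ of height greater
than $h_0$,
\begin{equation}\label{tight}
 \PP\bigl(Z_y>U^2w_y^2\bigm|X_y=t\bigr)\le C/U\qquad(U>0),
\end{equation}
uniformly in the height and in $t$. For $y=o$ and $t=0$ this is the second
assertion of Theorem~\ref{t:D}.

Normalize $w_y=1$. For $z\in T_y$ of height $j\ge h_0$ put
\[
 \mathsf a_z=\frac{w_zf_1(X_z)}{m_z(X_z)}\prod_{i<j}(1+Ce^{-ci})\asymp w_z,
 \qquad
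 \mathsf b_z=\frac{w_z^2}{m_z(X_z)}\asymp w_z^2,
\]
with the constants from \eqref{bounds}. Let $\E_z$ denote conditional
expectation given the types down to $z$, and let sums run over the children
$z'$ of $z$. For $j>h_0$, equations \eqref{one} and \eqref{conv}, together
with $\cL_2[k']1=1$, give
\[
 \E_z\sum\mathsf a_{z'}\le\mathsf a_z,\qquad
 \E_z\sum\mathsf b_{z'}=K\mathsf b_z,\qquad
 \E_z\sum w_{z'}^{5/2}\le Cw_z^{5/2}.
\]
Set $\Phi_z=(\mathsf a_z-\mathsf b_z/U)_+$. For positive numbers $a'$ and
$b'$ we have $(a'-b')_+\le a'-b'+b'(b'/a')^{1/2}$. Hence
\[
 \E_z\sum\Phi_{z'}\le\Phi_z-(K-1)\frac{\mathsf b_z}U
 +C\frac{\mathsf b_z}U\Bigl(\frac{w_z}U\Bigr)^{1/2}
 \le\Phi_z-\frac{\mathsf b_z}{2U}
\]
whenever $w_z\le\delta U$, for a small constant $\delta$.

Call $z$ \emph{alive} if it and all its ancestors in $T_y$ satisfy
$w\le\delta U$. Sum the last inequality over alive vertices of height greater
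than $h_0$. Since $\Phi\ge0$ and $\Phi_y\le C$, the sum of $w_z^2$ over these
vertices has mean at most $CU$. By Lemma~\ref{l:first}, the same holds after
adding all descendants of the alive vertices of height $h_0+1$. On the other
hand, the sum of $\mathsf a_z$ over a generation is a nonnegative
supermartingale. By the maximal inequality, all vertices of height greater
than $h_0$ are alive, except with probability $C/U$. Markov's inequality now
gives \eqref{tight}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:IPR}]
Here $\Lambda>0$ on $[0,2]$. All statements below hold with probability
tending to one. By Theorem~\ref{t:D} and Lemma~\ref{l:first},
\begin{equation}\label{upper}
 \|\varphi\|=e^{na_*+o(n)},\qquad
 \sum_zw_z^s\le e^{n\Lambda(s)+o(n)}\quad(0\le s\le2).
\end{equation}
We have $|\varphi_z|\le w_z$. Conversely, one of $|\varphi_z|$ and
$|\varphi_{z^-}|$ is at least $w_z/2$, and each vertex occurs in at most
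$K+1$ such pairs. Thus $w$ and $|\varphi|$ give the same exponents.

The inequality $u_z^2\ge N^{-\alpha}$ means $|\varphi_z|\ge e^{na+o(n)}$,
where $a=a_*-\frac\alpha2\log K$. By \eqref{upper}, the number of such $z$ is
at most $\exp\{n\min_s(\Lambda(s)-sa)+o(n)\}=N^{f(\alpha)+o(1)}$. If $a>-L$,
then $a=\Lambda'(s)$ for some $s\in(0,s_*)$, and the minimum equals $S(s)$.
Lemma~\ref{l:tail}, applied at exponents decreasing to $s$, gives the
matching lower bound. If $a\le-L$, then $f(\alpha)=1$, and the claim follows
by monotonicity in $\alpha$.

For $2q\le s_*$, \eqref{upper} bounds $\sum w_z^{2q}$ by
$e^{n\Lambda(2q)+o(n)}$. For $2q\ge s_*$ we have
\[
 \sum w_z^{2q}\le\Bigl(\sum w_z^{s_*}\Bigr)^{2q/s_*}\le e^{2qna_*+o(n)} .
\]
Lemma~\ref{l:tail} with $s\uparrow\min(2q,s_*)$ gives the same exponents from
below. Dividing by $\|\varphi\|^{2q}$ proves the formula for $I_q$.

Finally, the sum of $w_z^{s_*}$ over the depths at most $(1-\eps)n$ has mean
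at most $Ce^{(1-\eps)n\Lambda(s_*)}$. Since $s_*<2$, the corresponding sum of
$w_z^2$ is at most $e^{2(1-\eps)na_*+o(n)}$. This is $o(\|\varphi\|^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:inf}]
Let $G_n$ and $G$ be the resolvents of $H$ and $H_\infty$. Under $\PP$, use
\eqref{rec} also at the root and set $\varphi_o=\Gamma_o$. Then
$\varphi=G_n(E)\delta_o$ and $w_o=\jb{\Gamma_o}$.

Suppose $D=0$. By \eqref{tight} and \eqref{bounds}, the norms
$\|G_n(E)\delta_o\|$ are tight. They dominate $\|G_n(E+i\eta)\delta_o\|$,
which converges to $\|G(E+i\eta)\delta_o\|$ as $n\to\infty$. The latter norms
are thus tight uniformly in $\eta$. They increase as $\eta\downarrow0$, so
$B(E)<\infty$ almost surely.

Suppose $D>0$, and let $G^y$ be the resolvent on the infinite subtree of $y$.
With $\Gamma_y(\zeta)=G^y(\zeta)_{yy}$,
\[
 \|G(\zeta)\delta_o\|^2=|\Gamma_o(\zeta)|^2
 \Bigl(1+\sum_{o\to y}\|G^y(\zeta)\delta_y\|^2\Bigr).
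\]
As $\rho$ is bounded, $\PP(|\Gamma_y(\zeta)|>U)\le C/U$. The complex version
of \eqref{rec} then shows that $1/|\Gamma_o(E+i\eta)|$ is tight. Hence, on
$\{B(E)<\infty\}$, the corresponding quantity is almost surely finite for all
$K$ children. The probability $\pi_0$ of this event thus satisfies
$\pi_0\le\pi_0^K$, and so it is $0$ or $1$.

If $\pi_0=1$, the limits $\Gamma_y(E+i0)$ exist, are real, and satisfy
\eqref{rec}. Their law is a fixed point of $R$, so it is $p$. The first $n$
generations of the vector $G(E+i0)\delta_o\in\ell^2$ therefore have the law
of the stationary tree. Apply Lemma~\ref{l:growth} with $s\in(1,s_*)$, for
which $S(s)>0$ and $\Lambda'(s)>0$. For every large $n$, some entry of this
vector exceeds $e^{cn}$ with probability at least $c$. This is impossible for
an almost surely bounded vector, so $\pi_0=0$.

The last assertion is the Simon--Wolff theorem \cite{SW}, which states the
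following when $V_o$ has a density and is independent of the rest. If
$B(E)<\infty$ almost surely for almost every $E$ in a Borel set, then the
spectral measure of $\delta_o$ is almost surely pure point there. If
$B(E)=\infty$ almost surely for almost every $E$ in the set, then it almost
surely has no atoms there.
\end{proof}

\section{Discussion and outlook}

One convex function $\Lambda$ controls all the statistics considered here.
Its value at $s=1$ separates the two phases. Its tangent through the origin
gives the fractal dimension, and its Legendre transform gives the amplitude
counts. The inequality $2L>\log K$ places the point of tangency below $s=2$.
This excludes an ergodic phase and forces the $\ell^2$ mass to freeze, in
contrast with the Rosenzweig--Porter eigenvectors of \cite{FSS}.

There is no conflict with the continuous spectrum of the infinite tree. Each
eigenvector is concentrated far from the root, and its share of the spectral
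measure of the root tends to zero. The leaves are essential to this picture,
and we make no claim about random regular graphs.

We have determined exponents only. The analogy with branching random walks
suggests a correction $-\frac3{2s_*}\log n$ to $\log\|\varphi\|$, and a
nontrivial limit law for the largest weights. Neither is proved here. The
moments of order $q>1$ for heavy-tailed disorder also remain open, as does
the extension to models with several orbitals per site.

\appendix
\section{Appendix}

Throughout, $\|\cdot\|_1$ is the total variation norm. The map $R$ is
$K$-Lipschitz in this norm. Any variable $1/(V-Y)$, with $Y$ real and
independent of $V$, has density at most $\|\rho\|_\infty g^{-2}$.

\begin{lemma}\label{l:dens}
\textup{(a)} Let $Y=V-E-\Gamma_1-\dots-\Gamma_j$, where $j\le K+1$ and the
summands are independent. Suppose that each $\Gamma_i$ is zero or has density
at most $\|\rho\|_\infty g^{-2}$. Then $Y$ and $1/Y$ have densities at most
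$C\varpi$. If some $\Gamma_i$ has density at least $c\varpi$, both densities
are at least $c'\varpi$.

\textup{(b)} There is $h_0$ such that $c\varpi\le R^h\mu\le C\varpi$ for all
$h\ge h_0$ and all probability laws $\mu$.
\end{lemma}

\begin{proof}
(a) The density of $Y$ is bounded by $\|\rho\|_\infty$. If $Y=t$ with $|t|$
large, one summand has modulus at least $|t|/(K+2)$, and its density there is
at most $Ct^{-2}$. This gives the upper bound. For the lower bound, the sum
of the other terms lies in a fixed interval with probability at least $1/2$.
Inversion preserves $\varpi$.

(b) The upper bound follows from (a) for $h\ge2$. By admissibility there are
$v$ and $\delta>0$ such that $|v-E|<2\sqrt K$ and $\rho\ge c$ on
$[v-\delta,v+\delta]$. The M\"obius map $M(g)=1/(v-E-Kg)$ is elliptic. After
moving $v$ slightly, we may assume that its rotation number is irrational.
Every orbit then enters the set $\{|v-E-Kg|<\delta/4\}$ within a fixed number
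$j_0$ of steps.

The laws $R\mu$ are tight uniformly in $\mu$. For any $\delta'>0$, therefore,
$R\mu$ gives mass at least $c\delta'$ to the $\delta'$-neighbourhood of some
$g\in[-C,C]$. Let $j\le j_0$ be the first entrance time of $g$. Up to that
time the orbit is bounded by $\max(C,4/\delta)$. Run \eqref{rec} on a tree of
depth $j+1$, with i.i.d.\ values of law $R\mu$ in the last generation. With
probability bounded below, these values are all within $\delta'$ of $g$, and
the potentials at depths $1,\dots,j$ are all within $\delta'$ of $v$. If
$\delta'$ is small, then $E+\sum\Gamma_i$ at the root is within $\delta/2$ of
$v$. Hence $X_o$ has density at least $c$ on $[-\delta/2,\delta/2]$. In other
words, $R^{j+2}\mu$ has density at least $cg^{-2}$ on $|g|\ge2/\delta$.

The sum of two independent variables with this property has density at least
$c\varpi$ on all of $\R$. Since $K\ge2$, we get $R^{j+3}\mu\ge c\varpi$. By
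(a) this bound persists, with a smaller constant, up to $h_0=j_0+3$. For
larger $h$ apply the result to $R^{h-h_0}\mu$.
\end{proof}

\begin{proposition}\label{p:fixed}
The map $R$ has a unique fixed point $p$, and
\[
 \|R^h\mu-p\|_1\le Ce^{-ch}\qquad\text{for every probability law }\mu .
\]
Moreover, $k\asymp\varpi$ and $|k_h/k-1|\le Ce^{-ch}$.
\end{proposition}

\begin{proof}
\emph{Step 1: $R$ preserves holomorphic families.}
Let $\cA$ be the space of bounded holomorphic functions on $\mathbb C_+$ that
are continuous on $\mathbb C_+\cup\R$. A \emph{disc} is a family
$(\mu_\zeta)_{|\zeta|<1}$ of probability laws on $\R$ such that
$\zeta\mapsto\mu_\zeta(f)$ is holomorphic for every $f\in\cA$. Write
$\dot\mu(f)$ for its derivative at $\zeta=0$. Since $\operatorname{Re}
\mu_\zeta(f)$ is bounded by $\|\operatorname{Re}f\|_\infty$,
\begin{equation}\label{schwarz}
 |\dot\mu(f)|\le2\|\operatorname{Re}f\|_\infty .
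\end{equation}
For $f\in\cA$, the function
\[
 F(g)=\int\rho(v)\,f\Bigl(\frac1{v-E-g}\Bigr)dv
\]
also belongs to $\cA$. The integral
$\int F(g_1+\dots+g_K)\prod_i\mu_{\zeta_i}(dg_i)$ is bounded and separately
holomorphic in the $\zeta_i$, hence jointly holomorphic. On the diagonal it
equals $(R\mu_\zeta)(f)$. Thus $(R\mu_\zeta)$ is a disc. Its derivative at
zero is $K\dot\mu(\tilde F)$, where
\[
 \tilde F(g)=\int F(g+g_2+\dots+g_K)\prod_{i\ge2}\mu_0(dg_i).
\]
So the derivative of the image is a linear function of $\dot\mu$, and this
linear function depends only on $\mu_0$.

\emph{Step 2: contraction.}
We adapt the enlargement argument of \cite{EH}. Let $\mathsf R=R^{h_0}$, and
let $\eps=c/C$, with the constants of Lemma~\ref{l:dens}(b). Then
$\mathsf R\mu\ge\eps\,\mathsf R\mu'$ for all laws $\mu$ and $\mu'$. Hence, for
any disc,
\[
 \mu^{(1)}_\zeta=(1+\eps)\,\mathsf R\mu_\zeta-\eps\,\mathsf R\mu_0
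\]
is again a disc, with centre $\mathsf R\mu_0$. Repeat this operation $j$
times. By Step~1, the resulting disc has derivative $(1+\eps)^j$ times that
of $(\mathsf R^j\mu_\zeta)$. We may apply \eqref{schwarz} to it. Recentring
the original disc at a point $\zeta$, with radius $1-|\zeta|$, we conclude
that
\begin{equation}\label{contr}
 \Bigl|\frac d{d\zeta}(\mathsf R^j\mu_\zeta)(f)\Bigr|
 \le\frac{2(1+\eps)^{-j}}{1-|\zeta|}\,\|\operatorname{Re}f\|_\infty .
\end{equation}

\emph{Step 3: joining a given law to $\varpi$.}
Let $\mu$ be in the range of $R$. Let $\chi$ be the Cayley map from the unit
disc onto $\mathbb C_+$ with $\chi(0)=i$. For $g\sim\mu$, let $\mu_\zeta$ be
the average over $g$ of the harmonic measure at $\chi(\zeta\chi^{-1}(g))$.
Then $\mu_\zeta(f)=\E f(\chi(\zeta\chi^{-1}(g)))$, so this is a disc, and
$\mu_0=\varpi$. The real parts of functions in $\cA$ include all real
trigonometric polynomials in $\chi^{-1}$, so they suffice to compute
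$\|\cdot\|_1$. Integrating \eqref{contr} along $[0,1-\delta]$ gives
\[
 \|\mathsf R^j\mu_{1-\delta}-\mathsf R^j\varpi\|_1
 \le2(1+\eps)^{-j}\log(1/\delta).
\]
A sample $g'$ of $\mu_{1-\delta}$ is obtained by rotating $\chi^{-1}(g)$
through a random angle. This angle exceeds $\delta^{1/2}$ with probability at
most $C\delta^{1/2}$. Also $\PP(|g|>\delta^{-1/8})\le C\delta^{1/8}$. Outside
these events $|g-g'|\le C\delta^{1/4}$. By \eqref{rho},
$\|R\mu_{1-\delta}-R\mu\|_1\le C\delta^{\beta'}$, where
$\beta'=\min(1/8,\beta/4)$. Therefore
\[
 \|\mathsf R^j\mu-\mathsf R^j\varpi\|_1
 \le2(1+\eps)^{-j}\log(1/\delta)+CK^{h_0j}\delta^{\beta'} .
\]
Choose $\delta^{\beta'}=K^{-2h_0j}$. The right side is then exponentially
small in $j$. It follows that $\|R^h\mu-R^h\mu'\|_1\le Ce^{-ch}$ for all laws
$\mu$ and $\mu'$. Taking $\mu'=R\mu$ shows that $R^h\mu$ is a Cauchy
sequence. Its limit is the unique fixed point.

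\emph{Step 4: the kernels.}
Lemma~\ref{l:dens} gives $k\asymp\varpi$ and $k_h\le C\varpi$. For $h\ge1$
let $e_h=\|p_{h-1}-p\|_1$. Then $|r_h-r|\le Ce_h$, so
$|p_h-p|(g)\le C\min(\varpi(g),e_hg^{-2})$. Replace the $K-1$ summands in
$k_h$ one at a time and use Lemma~\ref{l:dens}(a). This gives
\[
 |k_h-k|(t)\le C\int\varpi(t+g)\min\bigl(\varpi(g),e_hg^{-2}\bigr)dg
 \le C\sqrt{e_h}\,\varpi(t),
\]
where we split the integral at $|g|=\sqrt{e_h}$.
\end{proof}

The last lemma transfers the Jensen argument of \cite{ASW,AW} to a fixed real
energy. The link is the invariance of Cauchy laws familiar from Lloyd's model
\cite{Lloyd}.

\begin{lemma}\label{l:Lyap}
We have $L>\frac12\log K$.
\end{lemma}

\begin{proof}
For $0<\eta\le1$ let $\Gamma^\eta$ be the Green function of $H_\infty$ at the
root, at energy $E+i\eta$. It satisfies \eqref{R} with $E+i\eta$ in place of
$E$. Let $p^\eta$ be the law of
$\operatorname{Re}\Gamma^\eta+\xi\operatorname{Im}\Gamma^\eta$, where $\xi$ is
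an independent standard Cauchy variable. The complex parameters of Cauchy
laws add under convolution and transform by $\zeta\mapsto-1/\zeta$ under that
map. Thus $p^\eta$ is a fixed point of \eqref{R} with $V+\eta\xi$ in place of
$V$. Consequently $p^\eta\le C\varpi$ and $\|Rp^\eta-p^\eta\|_1\to0$ as
$\eta\downarrow0$. Proposition~\ref{p:fixed} gives $\|p^\eta-p\|_1\to0$. By
harmonicity of the logarithm,
\[
 L^\eta:=-\E\log|\Gamma^\eta|=-\int p^\eta(g)\log|g|\,dg\longrightarrow L .
\]
Let $Y_1,\dots,Y_K$ be independent copies of $Y=\operatorname{Im}\Gamma^\eta$.
Since $\eta|\Gamma^\eta|^2\le Y\le1/\eta$, the variable $\log Y$ is
integrable. The recursion $Y=|\Gamma^\eta|^2(\eta+\sum Y_i)$ gives
\[
 2L^\eta-\log K\ge\E\log\frac{K^{-1}\sum_iY_i}{(\prod_iY_i)^{1/K}}\ge0 .
\]
If $2L\le\log K$, it follows that $Y_1/Y_2\to1$ in probability as
$\eta\downarrow0$.

Write $Y_1=b/((V-a)^2+b^2)$, where $V$ is independent of $(a,b,Y_2)$. Except
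with probability $C/U$, the quantities $|V|$, $|a|$ and $b$ are at most $U$,
uniformly in $\eta$. On that event, $|Y_1/Y_2-1|\le\delta$ confines $(V-a)^2$
to an interval of length $CU^2\delta$ determined by $(b,Y_2)$. Hence
\[
 \PP(|Y_1/Y_2-1|\le\delta)\le C/U+CU\sqrt\delta .
\]
This is less than $1/2$ for suitable fixed $U$ and $\delta$, a contradiction.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AAT} R. Abou-Chacra, P. W. Anderson, D. J. Thouless, A
selfconsistent theory of localization, J. Phys. C 6 (1973).

\bibitem{AK} V. Acosta, A. Klein, Analyticity of the density of states in the
Anderson model on the Bethe lattice, J. Stat. Phys. 69 (1992).

\bibitem{AL} A. Aggarwal, P. Lopatto, Mobility edge for the Anderson model on
the Bethe lattice, preprint (2025).

\bibitem{AM} M. Aizenman, S. Molchanov, Localization at large disorder and at
extreme energies: an elementary derivation, Comm. Math. Phys. 157 (1993).

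\bibitem{ASW} M. Aizenman, R. Sims, S. Warzel, Stability of the absolutely
continuous spectrum of random Schr\"odinger operators on tree graphs, Probab.
Theory Related Fields 136 (2006).

\bibitem{canopy} M. Aizenman, S. Warzel, The canopy graph and level
statistics for random operators on trees, Math. Phys. Anal. Geom. 9 (2006).

\bibitem{AW} M. Aizenman, S. Warzel, Resonant delocalization for random
Schr\"odinger operators on tree graphs, J. Eur. Math. Soc. 15 (2013).

\bibitem{Bapst} V. Bapst, The large connectivity limit of the Anderson model
on tree graphs, J. Math. Phys. 55 (2014).

\bibitem{Big} J. D. Biggins, Chernoff's theorem in the branching random walk,
J. Appl. Probab. 14 (1977).

\bibitem{Birk} G. Birkhoff, Extensions of Jentzsch's theorem, Trans. Amer.
Math. Soc. 85 (1957).

\bibitem{DAKS} A. De Luca, B. L. Altshuler, V. E. Kravtsov, A. Scardicchio,
Anderson localization on the Bethe lattice: nonergodicity of extended states,
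Phys. Rev. Lett. 113 (2014).

\bibitem{DS} B. Derrida, H. Spohn, Polymers on disordered trees, spin
glasses, and traveling waves, J. Stat. Phys. 51 (1988).

\bibitem{EH} C. J. Earle, R. S. Hamilton, A fixed point theorem for
holomorphic mappings, Proc. Sympos. Pure Math. 16 (1970).

\bibitem{Fyo} Y. V. Fyodorov, Kac--Rice inspired approach to non-Hermitian
random matrices, arXiv:2506.21058.

\bibitem{FSS} Y. V. Fyodorov, M. Shcherbina, T. Shcherbina, Eigenvector
occupation statistics and extremes in the Rosenzweig--Porter model,
arXiv:2611.12858.

\bibitem{Klein} A. Klein, Extended states in the Anderson model on the Bethe
lattice, Adv. Math. 133 (1998).

\bibitem{KAI} V. E. Kravtsov, B. L. Altshuler, L. B. Ioffe, Non-ergodic
delocalized phase in Anderson model on Bethe lattice and regular graph, Ann.
Physics 389 (2018).

\bibitem{KS} H. Kunz, B. Souillard, Sur le spectre des op\'erateurs aux
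diff\'erences finies al\'eatoires, Comm. Math. Phys. 78 (1980).

\bibitem{Lloyd} P. Lloyd, Exactly solvable model of electronic states in a
three-dimensional disordered Hamiltonian: non-existence of localized states,
J. Phys. C 2 (1969).

\bibitem{MG} C. Monthus, T. Garel, Anderson localization on the Cayley tree:
multifractal statistics of the transmission at criticality and off
criticality, J. Phys. A 44 (2011).

\bibitem{PW} R. Poudevigne, P. Wildemann, $\mathbb H^{2|2}$-model and
vertex-reinforced jump process on regular trees: infinite-order transition
and an intermediate phase, Comm. Math. Phys. 405 (2024).

\bibitem{SW} B. Simon, T. Wolff, Singular continuous spectrum under rank one
perturbations and localization for random Hamiltonians, Comm. Pure Appl.
Math. 39 (1986).

\bibitem{STM} M. Sonner, K. S. Tikhonov, A. D. Mirlin, Multifractality of
wave functions on a Cayley tree: from root to leaves, Phys. Rev. B 96 (2017).

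\bibitem{TM} K. S. Tikhonov, A. D. Mirlin, Fractality of wave functions on a
Cayley tree: difference between tree and locally treelike graph without
boundary, Phys. Rev. B 94 (2016).

\bibitem{vSW} P. von Soosten, S. Warzel, Non-ergodic delocalization in the
Rosenzweig--Porter model, Lett. Math. Phys. 109 (2019).

\end{thebibliography}

\end{document}
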